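\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\TT}{\mathbb T}
\newcommand{\one}{\mathbf 1}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fc}{\mathfrak c}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\KK}{\mathrm K}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\UU}{U}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Gal}{Gal}
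\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\edim}{edim}
\newtheorem{lem}{Lemma}
\numberwithin{lem}{section}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\theoremstyle{definition}
\newtheorem{ex}[lem]{Example}
\numberwithin{equation}{section}

\title[Eisenstein primes for unitary groups]{Mass formulas, $K$-groups and Eisenstein primes for unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the primes $p$ for which a cusp form on a quasi-split unitary group $\UU(n)$, Steinberg at given split places and spherical elsewhere, is congruent mod $p$ to the trivial representation. Martin and Wakatsuki obtained such congruences from a mass formula when $n$ is an odd prime, assuming the endoscopic classification for inner forms. We obtain them for all $n$ without that assumption, and we prove a converse up to certain even $K$-groups.

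Over imaginary quadratic fields, we determine the primes of congruence for $n=3$ and $n=4$, apart from small and bad primes. For $n=4$ the mass accounts for all of them. For $n=3$ it does not: the primes dividing the order of $\KK_2$ of the ring of integers also occur.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Mazur \cite{Maz} proved that, for primes $p\ge5$ and $\ell$, some weight 2 cusp form of level $\ell$ is congruent mod $p$ to the Eisenstein series exactly when $p\mid \ell-1$. Martin \cite{Mar} derived the existence half from Eichler's mass formula, and Martin and Wakatsuki \cite{MW} carried that method to higher rank. Their main result \cite[Theorem A*, Theorem 5.7]{MW} gives congruences between the trivial representation and non-endoscopic cusp forms on $\UU(n)$. It requires $n$ to be an odd prime, and for $n>3$ it assumes the endoscopic classification for inner forms.

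In this paper, we remove these restrictions and take up the other half of Mazur's theorem, by asking exactly which primes occur.

Let $E/F$ be a CM extension with quadratic character $\chi$, let $d=[F:\Q]$, and let $G'=\UU(n)$ be the associated quasi-split unitary group, with $n\ge2$. Fix a non-empty finite set $\Sigma$ of finite places of $F$ which split in $E$. If $n$ is even, we assume $|\Sigma|\equiv dn/2 \bmod 2$. For finite $v\notin\Sigma$, fix a special maximal compact subgroup $K_v\subset G'(F_v)$, which is hyperspecial if $v$ is unramified in $E$ and is the standard one for almost all $v$.

We say a cuspidal representation $\pi$ of $G'(\A)$ has \emph{level $\Sigma$} if
\begin{enumerate}
\item[(i)] for $v\mid\infty$, $\pi_v$ is the holomorphic discrete series of weight $n$, i.e., the one with the infinitesimal character of the trivial representation;
\item[(ii)] $\pi_v$ is $K_v$-spherical for finite $v\notin\Sigma$; and
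\item[(iii)] for $v\in\Sigma$, $\pi_v=\St\otimes\mu_v$ is an unramified twist of Steinberg.
\end{enumerate}
Such a $\pi$ is \emph{Hecke congruent to $\one$ mod $p$} if, at almost all places, its spherical Hecke eigenvalues agree with those of the trivial representation modulo a fixed prime of $\overline\Q$ above $p$. We call $p$ an \emph{Eisenstein prime} if this happens for some $\pi$ of level $\Sigma$ whose central character and twists $\mu_v$ are all trivial. The relevant mass is
\[
m=2^{-d(n-1)}\prod_{r=2}^n|L(1-r,\chi^r)|\prod_{v\in\Sigma}\prod_{r=1}^{n-1}(q_v^r-1).
\]

\begin{thma}
Let $p$ be any prime dividing $m$. Then there is a cuspidal $\pi$ of level $\Sigma$ which is Hecke congruent to $\one$ mod $p$ and has cuspidal base change to $\GL_n(\A_E)$. Its central character and the $\mu_v$ can be taken of $p$-power order, and trivial if $p\nmid n$. In particular, every prime $p\nmid n$ dividing $m$ is Eisenstein.
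\end{thma}

Besides allowing all $n$, for $p\nmid n$ this removes the class number from the hypothesis of \cite[Theorem 5.7]{MW} and the twist from its conclusion. We use Mok's classification \cite{Mok} only for the quasi-split group. The results on which it was conditional are proved in the preprints \cite{AGIKMS} and \cite{HD}.

For the converse, let $k_r$ be the order of the subgroup of $\KK_{2r}(\fo_E)\otimes\Z[\frac12]$ on which $\Gal(E/F)$ acts by $\chi^r$. This is the eigenspace that $L$-values at negative integers do not measure.

\begin{thmb}
Let $p>n+1$ be unramified in $E$ and prime to $\Sigma$. If $p$ is Eisenstein, then either $p\mid m$, or $p\mid k_r$ for some $1\le r\le n-2$, where $r\ne1$ if $n$ is even.

In particular, if $p$ does not divide the class number of the maximal totally real subfield of $E(\mu_p)$, then $p$ is Eisenstein if and only if $p\mid m$.
\end{thmb}

One might hope that $p\mid m$ is always the exact criterion. The next result confirms this for $n=4$ over $\Q$, and corrects it for $n=3$.

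\begin{thmc}
Let $F=\Q$, let $N$ be the product of the primes in $\Sigma$, and let $p>n+1$ be a prime which is unramified in $E$ and does not divide $N$.
\begin{enumerate}
\item For $n=3$, the prime $p$ is Eisenstein if and only if it divides
\[ \#\KK_2(\fo_E)\cdot L(-2,\chi)\prod_{\ell\mid N}(\ell^2-1). \]
\item For $n=4$, the prime $p$ is Eisenstein if and only if it divides
\[ L(-2,\chi)\prod_{\ell\mid N}(\ell^2-1)(\ell^3-1). \]
\end{enumerate}
\end{thmc}

For instance, take $n=3$, $E=\Q(\sqrt{-303})$ and $N=2$. Then $m=1823$, but the Eisenstein primes other than $2,3,101$ are $11$ and $1823$ (Example \ref{ex}).

These results stop short of a complete classification. For $n\ge5$, and for $n=3,4$ with $F\ne\Q$, we do not decide whether $p\mid k_r$ forces a congruence. We also have no converse at small or bad primes.

We know of no earlier converse to \cite{MW}, and of no earlier construction of cusp forms on $\UU(3)$ from $\KK_2$. Other work on Eisenstein congruences for unitary groups, such as \cite{Tak}, starts from Klingen Eisenstein series and critical $L$-values.

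We now describe the proofs and their sources. Theorem A follows the two steps of \cite{MW}. We apply their mass argument to one fiber of the determinant, and we transfer to $G'$ using the observation of Kottwitz \cite{Kot92} that endoscopy disappears for division algebras. Theorem B uses Ribet's lattice method \cite{Rib}, in the polarized form due to Bella\"iche and Chenevier \cite{BC09,BC11}.

Most of the work goes into the factor $\#\KK_2(\fo_E)$ in Theorem C. We show that the relevant deformation ring is cut out by an alternating matrix, and deduce from a connectedness theorem that it has an irreducible point. We then prove that this point is automorphic by the method of Skinner and Wiles \cite{SW}. The versions of that method for unitary groups in \cite{Tho15,ANT} do not apply, since our residual constituents are not all conjugate self-dual. Following Newton and Thorne \cite{NT}, we make use of Brochard's freeness criterion \cite{Bro}, which here replaces patching.

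Sections \ref{sec:mass} and \ref{sec:bc} prove Theorem A. Section \ref{sec:conv} proves Theorem B and Theorem C(2). Section \ref{sec:def} constructs the Galois representation needed for Theorem C(1), and Section \ref{sec:aut} proves its automorphy.

\subsection*{Notation}
We write $\A$ for the adeles of $F$, $\fo_E$ for the integers of $E$, and $q_v$ for the size of the residue field at $v$. For a rational number $\alpha$, $p\mid\alpha$ means that $p$ divides its numerator. The absolute Galois group of $E$ is $\Gal_E$. The $p$-adic cyclotomic character is $\epsilon$, its reduction is $\omega$, and $h^i=\dim H^i$. We fix embeddings of $\overline\Q$ in $\mathbb C$ and $\overline\Q_p$.

\section{Congruences from mass formulas}\label{sec:mass}

By our parity assumption and \cite[\S2]{Clo}, $G'$ has an inner form $G$ which is compact at infinity, is the multiplicative group of a division algebra at each $v\in\Sigma$, and is quasi-split elsewhere. Let $Z=\UU(1)$ be its center and $G^1$ the kernel of $\det:G\to\UU(1)$. For $v\in\Sigma$ or $v\mid\infty$, let $K_v$ be the maximal compact subgroup of $G_v=G(F_v)$. Put $K=\prod K_v$ and $K^1=K\cap G^1(\A)$.

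For $x\in\Cl(K)=G(F)\bs G(\A)/K$, let $w_x=|G(F)\cap xKx^{-1}|$. The mass of $K$ is $\sum_x1/w_x$, and the mass of $K^1$ is defined in the same way for $G^1$. By \cite[Proposition 2.13]{GHY}, the mass of $K^1$ is $m$. Here the special places contribute no local factor, and the factor at $v\in\Sigma$ is computed in the proof of \cite[Proposition 5.8]{MW}.

\begin{prop}\label{prop:mass}
Suppose $p\mid m$. Then $G(\A)$ has an automorphic representation $\sigma$, not $1$-dimensional, which has $K$-fixed vectors and is Hecke congruent to $\one$ mod $p$. Its central character and the characters $\sigma_v$, $v\in\Sigma$, have $p$-power order, and can be taken trivial if $p\nmid n$.
\end{prop}

\begin{proof}
Consider the finite abelian group $H=G(\A)/G(F)G^1(\A)K$. The $1$-dimensional representations account for the functions on $\Cl(K)$ which factor through $H$. The others span the space of $\phi$ with $\sum_{x\in Y}\phi(x)/w_x=0$ for every fiber $Y$ of $\Cl(K)\to H$. Let $\mathcal B$ and $\mathcal S$ be the $\overline\Z_p$-valued functions in these two spaces.

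Let $Y$ be the fiber over the identity. The group of pairs $(\gamma,k)\in G(F)\times K$ with $\det\gamma=\det k$ acts on $G^1(\A)$ by $g\mapsto\gamma gk^{-1}$. Its orbits are the points $y\in Y$, with stabilizers of order $w_y$. It contains $G^1(F)\times K^1$ with index $u=|\det G(F)\cap\det K|$. Comparing volumes gives
\[ \sum_{y\in Y}u/w_y=m. \]
The group $\det G(F)\cap\det K$ consists of roots of unity of $E$, and all roots of unity of $E$ lie in $Z(F)\cap K$. So $u\mid w_y$ for all $y$. Fix $y\in Y$. Then $1_Y-m(w_y/u)1_{y}$ lies in $\mathcal S$ and is congruent to $1_Y\in\mathcal B$.

Hence the reductions of $\mathcal S$ and $\mathcal B$ have nonzero intersection. Consider the commuting Hecke operators $T_g$, where $g\in Z(\A)$, or $g\in G_v$ with $v$ unramified in $E$. This includes $v\in\Sigma$, where $K_v$ is normal with cyclic quotient. An eigenvector in the intersection has the eigenvalues of the reduction of a character $\psi$ of $H$. By the Deligne--Serre lemma, some $\sigma$ occurring in $\mathcal S$ is congruent to $\psi$ for all these operators. After twisting, we may take $\psi=\one$. The central character $\eta$ and the $\sigma_v$, $v\in\Sigma$, are then of finite order and congruent to $1$, so they have $p$-power order.

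If $p\nmid n$, choose a power $\eta'$ of $\eta$ with $\eta'^n=\eta$, and twist by $\eta'^{-1}\circ\det$. This preserves the level and the congruence, and makes the central character trivial. Now $\sigma_v^n=1$ for $v\in\Sigma$, so $\sigma_v=1$.
\end{proof}

\section{Base change}\label{sec:bc}

We recall what we need from \cite[Theorems 2.5.1, 2.5.2, 5.1.2]{Mok}. A parameter $\psi=\boxplus_i\,\mu_i\boxtimes\nu_i$ for $G'$ determines an automorphic representation $\Pi_\psi$ of $\GL_n(\A_E)$, induced from discrete ones, and a packet at each place. At a split place the packet is the local component of $\Pi_\psi$. The tempered packets are $L$-packets, compatible with parabolic induction. Each discrete automorphic representation lies in a global packet, and its base change is $\Pi_\psi$. If $\Pi_\psi$ is cuspidal, then every member of the global packet is discrete automorphic. Finally, the stable discrete part of the trace formula is
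\begin{equation}\label{eq:stable}
\sum_\psi c_\psi\prod_v\varphi'_v(\psi_v),
\end{equation}
where $c_\psi=1$ if $\Pi_\psi$ is cuspidal. Here $\varphi'_v(\psi_v)$ is a combination of the characters in the local packet, and is their sum in the tempered case.

Call a cuspidal representation $\Pi$ of $\GL_n(\A_E)$ \emph{$\Sigma$-special} if it is conjugate self-dual, has the infinitesimal character of the trivial representation, and is an unramified twist of Steinberg above $\Sigma$. Its archimedean components show that it is a parameter for $G'$. It is tempered at all places \cite{Car}.

\begin{prop}\label{prop:bc}
Let $\sigma$ be an irreducible representation of $G(\A)$ which is trivial at infinity, is an unramified character at each $v\in\Sigma$, and is not $1$-dimensional. Then $\sigma$ is automorphic if and only if there is a $\Sigma$-special $\Pi$ such that $\Pi_v=\St\otimes\sigma_v$ for $v\in\Sigma$, and $\sigma_v$ lies in the packet of $\Pi_v$ for all other finite $v$.

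In this case, replacing $\sigma_v$ by $\St\otimes\sigma_v$ for $v\in\Sigma$, and by the holomorphic discrete series of weight $n$ for $v\mid\infty$, gives a cuspidal representation of $G'(\A)$ with base change $\Pi$.
\end{prop}

\begin{proof}
Let $\varphi$ be a test function on $G(\A)$ with transfer $\varphi'$ to $G'$, and let $v\in\Sigma$. Every regular element of $G_v$ is elliptic, while each proper elliptic endoscopic group becomes a proper Levi subgroup of $\GL_n$ at $v$. So $\varphi$ transfers to zero on these groups. By the stabilization \cite{Art}, the trace of $\varphi$ on $L^2(G(F)\bs G(\A))$ equals \eqref{eq:stable}. Since $\varphi'_v$ has trace zero on properly induced representations, only the simple parameters $\psi=\mu\boxtimes\nu$ contribute. We separate these by their Hecke eigenvalues and use linear independence of characters.

Suppose $\sigma$ is automorphic, and let $\psi$ be its parameter. Then $\psi$ has the infinitesimal character of the trivial representation. For $v\in\Sigma$, the elliptic character of the unitary representation $\Pi_{\psi,v}$, viewed as a virtual character of $G_v$, contains $\sigma_v$. Up to sign, the multiplicity is the Euler--Poincar\'e characteristic of $\Pi_{\psi,v}\otimes\sigma_v^{-1}$ \cite[\S2]{Kot88}. By Casselman's theorem \cite[XI.3]{BW}, this twist is therefore trivial or Steinberg.

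If $\dim\nu>1$, then $\Pi_{\psi,v}$ is not generic, so it is a character. Strong approximation then shows that $\Pi_\psi$ is a character. Thus $\sigma$ is a character at almost all split places, and strong approximation for $G^1$ makes $\sigma$ a character, a contradiction. Hence $\Pi_\psi$ is $\Sigma$-special.

For a $\Sigma$-special $\Pi$, the local character identities show that its term in \eqref{eq:stable} is, up to sign, the sum of the characters of the $\sigma$ described in the statement. This proves the equivalence. The last representation in the statement belongs to the global packet of $\Pi$, so it is discrete automorphic. It is cuspidal because it is tempered at infinity.
\end{proof}

Theorem A follows from Propositions \ref{prop:mass} and \ref{prop:bc}.

\section{Necessary conditions}\label{sec:conv}

Let $p$ be as in Theorem B. Put $L=E(\mu_p)$ and $\Delta=\Gal(L/F)$. Thus $\Delta=\Delta_E\times\langle c\rangle$, where $\Delta_E=\Gal(L/E)\simeq\F_p^\times$ and $c$ is complex conjugation. For a character $\eta:\Delta\to\F_p^\times$, let $\Sh(\eta)\subset H^1(F,\eta)$ consist of the classes whose restriction to $L$ is unramified everywhere and trivial above $p$.

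\begin{lem}\label{lem:Sh}
Let $1\le r\le n-1$. Then $\Sh(\chi^r\omega^{-r})\neq0$ if and only if $p\mid k_r$. The number $L(-r,\chi^{r+1})$ is $p$-integral, and $p$ divides it if and only if $\Sh(\chi^{r+1}\omega^{-r})\ne0$.
\end{lem}

\begin{proof}
By the Quillen--Lichtenbaum theorem \cite[VI.8]{Wei}, we have $\KK_{2r}(\fo_E)\otimes\Z_p\simeq H^2(\fo_E[1/p],\Z_p(r+1))$. The character $\omega^r$ is nontrivial at each place above $p$, so the local groups $H^2(E_w,\mu_p^{\otimes(r+1)})$ vanish there. By Poitou--Tate duality, $\Sh(\chi^e\omega^{-r})$ is dual to the $\chi^e$-part of $\KK_{2r}(\fo_E)/p$.

Wiles's theorem \cite{Wil} (see \cite{Kol}) says that, up to a $p$-adic unit, $L(-r,\chi^{r+1})$ is the ratio of the orders of the $\chi^{r+1}$-parts of $H^2(\fo_E[1/p],\Z_p(r+1))$ and $H^0(E,\Q_p/\Z_p(r+1))$. The latter group vanishes because $r+1<p-1$.
\end{proof}

To a $\Sigma$-special $\Pi$ one attaches a representation $\rho:\Gal_E\to\GL_n(\overline\Q_p)$, compatible with $\Pi$ at all finite places \cite[Theorem 2.1.1]{BLGGT}, \cite{Car}. We normalize it so that the trivial representation would give $\bigoplus_{i=0}^{n-1}\epsilon^i$. It is irreducible, being semisimple and indecomposable at $\Sigma$. By \cite{BC11}, it carries a nondegenerate \emph{symmetric} pairing with
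\begin{equation}\label{eq:pair}
\langle\rho(g)x,\rho(cgc)y\rangle=\epsilon^{n-1}(g)\langle x,y\rangle .
\end{equation}

\begin{proof}[Proof of Theorem B]
If $q_v^r\equiv1\bmod p$ for some $v\in\Sigma$ and $1\le r\le n-1$, then $p\mid m$ by Lemma \ref{lem:Sh}. So assume that $1,\omega,\dots,\omega^{n-1}$ are distinct at each place above $\Sigma$.

Let $\pi$ exhibit $p$ as an Eisenstein prime. Its base change $\Pi$ is Steinberg at $\Sigma$, so its parameter is cuspidal and $\Pi$ is $\Sigma$-special. For finite $v\notin\Sigma$, the tempered spherical representation $\pi_v$ is a constituent of a unitary unramified principal series \cite[Chapter V]{Mac}, so $\Pi_v$ is unramified. Thus $\rho$ is unramified away from $\Sigma$ and $p$, and crystalline above $p$. Its semisimplified reduction is $\bigoplus\omega^i$.

The representation $\rho$ factors through the maximal pro-$p$ extension of $L$. Lift $\Delta$ to a subgroup of the Galois group of this extension over $F$, containing $c$. Choose a basis $v_0,\dots,v_{n-1}$ with $\Delta_E$ acting on $v_i$ by $\epsilon^i$, and let $a_{ij}$ be the matrix entries of $\rho$.

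Put $t=\lfloor n/2\rfloor$. Over a field of definition, consider the vectors $x$ such that the coordinates of index $<t$ of all $\rho(g)x$ are integral. They form a stable lattice, by irreducibility. Its reduction has no submodule $\omega^j$ with $j\ge t$, since a vector lifting a generator would be divisible by the uniformizer.

Take a submodule of the reduction which is minimal among those having a constituent $\omega^j$ with $j\ge t$. It has a quotient $V$ which is a nonsplit extension
\[ 0\to\omega^i\to V\to\omega^j\to0,\qquad i<t\le j. \]
Rescale the $v_i$ to span the lattice. Then the class of $V$ is given on $\Gal_L$ by the homomorphism $b=\bar a_{ij}$.

At a place above $\Sigma$, $\rho$ has a filtration with pieces $\epsilon^{n-1},\dots,\epsilon,1$, starting from the subrepresentation. So $\omega^j$ is locally a submodule of $V$, and $V$ splits there. Above $p$, $V$ comes from a Fontaine--Laffaille module \cite{FL}, in which the submodule is the smaller step of the filtration. The divided Frobenius of lowest index kills this step, and its image is a stable complement. So $V$ splits there too.

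With $r=j-i$, we have shown that $b$ is a nonzero element of $\Sh(\chi^r\omega^{-r})\oplus\Sh(\chi^{r+1}\omega^{-r})$, after extending scalars.

Suppose $i+j=n-1$. The pairing \eqref{eq:pair} is antidiagonal in our basis. Taking $x=v_j$ and $y=\rho(cg^{-1}c)v_j$, and using symmetry, we get
\[ a_{ij}(g)=\epsilon^{n-1}(g)\,a_{ij}(cg^{-1}c). \]
Hence $b(cgc)=-b(g)$ on $\Gal_L$. So $b$ belongs to the odd character $\chi^{r+1}\omega^{-r}$, and $p\mid m$ by Lemma \ref{lem:Sh}.

If $i+j\neq n-1$, then $r\le n-2$, and $r\ne1$ when $n$ is even. Lemma \ref{lem:Sh} gives $p\mid m$ or $p\mid k_r$.

Finally, $\chi^r\omega^{-r}$ is even. So a nonzero class in $\Sh(\chi^r\omega^{-r})$ gives an unramified cyclic extension of degree $p$ of the maximal totally real subfield of $L$. Together with Theorem A, this proves the last assertion.
\end{proof}

Now let $F=\Q$. We have $\zeta(-1)=-1/12$ and $\zeta(-3)=1/120$. Also $k_2=1$, as $\KK_4(\Z)=0$ \cite{Rog}, and $k_1$ is the odd part of $\#\KK_2(\fo_E)$, as $\#\KK_2(\Z)=2$. So Theorems A and B give all of Theorem C except for the following statement.

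\begin{thm}\label{thm:K2}
Let $F=\Q$ and $n=3$, and let $p$ be as in Theorem C. If $p\mid\#\KK_2(\fo_E)$ and $p\nmid m$, then $p$ is Eisenstein.
\end{thm}

\begin{ex}\label{ex}
Let $E=\Q(\sqrt{-303})$, in which $2$ splits, and take $n=3$ and $N=2$. The group $\KK_2(\fo_E)$ has order $22$ \cite{BG}. One computes
\[ -\tfrac72L(-2,\chi)=\sum_{a=1}^{151}\chi(a)\,a(303-2a)=102088, \]
so $L(-2,\chi)=-2^4\cdot1823$ and $m=1823$, which is prime. Thus $11$ is an Eisenstein prime which does not divide the mass.
\end{ex}

\section{Deformations for $\UU(3)$}\label{sec:def}

For the rest of the paper we keep the hypotheses of Theorem \ref{thm:K2}. They imply that each $\ell\mid N$ has order at least $3$ mod $p$, and that
\begin{equation}\label{eq:Sh}
\Sh(\omega^{-1})=\Sh(\chi\omega^{-2})=0,\qquad \Sh(\chi\omega^{-1})\neq0 .
\end{equation}
We will twice use Grothendieck's connectedness theorem \cite[\S19.2]{BS}, in the following form.

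\begin{lem}\label{lem:conn}
Let $B$ be a complete Noetherian local domain and $J$ a proper ideal with $b$ generators. If $\Spec B/J$ is the union of two proper closed subsets, then their intersection has dimension at least $\dim B-b-1$.
\end{lem}

\subsection{Adapted representations}\label{sec:adapted}
Index rows and columns by $1,0,-1$. Let $\cG=\SL_3\rtimes\langle\theta\rangle$, where $\theta$ is the pinned involution, and let $\fg=\mathfrak{sl}_3$. Define $r_0:\Gal_\Q\to\cG(\Z_p)$ by
\[ r_0=\diag(\epsilon,1,\epsilon^{-1})\,\theta^{(1-\chi)/2}. \]
Under $\bar r_0$, the module $\fg$ is the sum of the characters $1,\chi,\omega^{\pm1},\chi\omega^{\pm1},\chi\omega^{\pm2}$. In terms of matrix units, the lower triangular matrices
\[ f=E_{0,1}+E_{-1,0},\qquad f'=E_{0,1}-E_{-1,0},\qquad f^2=E_{-1,1} \]
span $\omega^{-1}$, $\chi\omega^{-1}$ and $\chi\omega^{-2}$, respectively. The centralizer $\fc$ of $f$ is spanned by $f$ and $f^2$.

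Let $\Gamma$ be the Galois group over $\Q$ of the maximal pro-$p$ extension of $L$ unramified outside $pN$. Write $\Gamma=\Gamma^1\rtimes\Delta$ with $\Gamma^1$ pro-$p$. Call a continuous homomorphism $r:\Gamma\to\cG(A)$ \emph{adapted} if it equals $r_0$ on $\Delta$. We write $\rho=(a_{ij})$ for its restriction to $\Gal_E$. Then
\begin{equation}\label{eq:dual}
a_{ij}(g)=a_{-j,-i}(cg^{-1}c).
\end{equation}
The torus $T=\{\diag(t,1,t^{-1})\}$ acts on adapted representations by conjugation, and $a_{ij}$ has weight $i-j$.

Over a field, each $\rho$-stable subspace is spanned by coordinate vectors. So \eqref{eq:dual} gives:
\begin{equation}\label{eq:irr}
\text{if $a_{01}\ne0$, then $\rho$ is lower triangular or absolutely irreducible.}
\end{equation}

For each place $w\mid pN$ of $E$, choose a decomposition group $\Gamma_w$ whose prime-to-$p$ part $\Delta_w$ lies in $\Delta$. Call an adapted $r$ \emph{admissible} if
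\begin{enumerate}
\item[(a)] $\rho|_{\Gamma_w}$ is upper triangular for all $w\mid pN$, and
\item[(b)] its diagonal is that of $r_0$ for $w\mid N$.
\end{enumerate}
Since $\Delta_w$ separates the coordinate lines, these conditions only assert the existence of a stable flag with suitable graded pieces. They do not depend on our choices.

For $w\mid N$, conditions (a) and (b) say that a Frobenius element commuting with $\Delta_w$ acts as in $r_0$, and that a generator of tame inertia acts by $\exp X$. Here $X$ is arbitrary in the rank $2$ module of superdiagonal matrices. Over $\Q$ we also impose:
\begin{enumerate}
\item[(c)] for $w\mid p$, the diagonal agrees with $r_0$ on inertia, and the two extensions on the superdiagonal are finite flat up to twist.
\end{enumerate}
In characteristic zero, (a) makes $\rho$ ordinary, hence semistable, and (c) makes it crystalline.

\subsection{An alternating presentation}
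Let $R$ be the complete local $\Z_p$-algebra classifying admissible lifts of $\bar r_0$ satisfying (c).

\begin{lem}\label{lem:alt}
We have $R=\Z_p[[x_1,\dots,x_g]]/(Bx)$, where $B$ is an alternating $g\times g$ matrix with entries in the maximal ideal, and $(Bx)$ is generated by the entries of the vector $Bx$.
\end{lem}

\begin{proof}
We first check that the local conditions, taken up to conjugacy, are formally smooth, and compute their tangent spaces $\cL_v\subset H^1(\Q_v,\fg)$.

At a prime ramified in $E$, the condition is that $\rho$ be unramified. This is smooth, with $\dim\cL_v=h^0(\Q_v,\fg)$. At $v\mid N$, the description above gives smoothness and $\dim\cL_v=2=h^0(\Q_v,\fg)$. At $p$, we lift in three stages. The unramified characters on the diagonal lift. The finite flat classes on the superdiagonal lift by Kummer theory for units. The corner is unobstructed because $H^2(\Q_p,\chi\omega^2)=0$. The three stages contribute $h^0(\Q_p,\fg)$, $2$ and $1$ to $\dim\cL_p$.

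The tangent space of $R$ is the Selmer group $H^1_\cL(\fg)$; let $g$ be its dimension. We have $h^0(\Q,\fg)=h^0(\Q,\fg(1))=1$, the latter space being spanned by $f$, and $h^0(\mathbb R,\fg)=3$. So the Greenberg--Wiles formula shows that the dual Selmer group also has dimension $g$.

Let $\fg_R$ be the adjoint of the universal representation, and let $S_0$ be the set of primes dividing $pN$ or ramified in $E$. For $v\in S_0$, let $U_v=[\fg_R\to Z_v]$ in degrees $0,1$, where $Z_v$ is the module of local cocycles tangent to the condition at $v$. By smoothness, $Z_v$ is free and compatible with base change. Form the Selmer complex
\[
C=\mathrm{Cone}\Bigl(C^\bullet(\Gal_{\Q,S_0},\fg_R)\oplus\bigoplus_vU_v\longrightarrow\bigoplus_vC^\bullet(\Q_v,\fg_R)\Bigr)[-1].
\]
By Poitou--Tate duality, its cohomology modulo $\fm_R$ has dimensions $1,g,g,1$. So $C$ is represented by a minimal complex $R\to R^g\to R^g\to R$ in degrees $0$ to $3$. Let $(x_1,\dots,x_g)$ be the last map.

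We claim that $p,x_1,\dots,x_g$ generate $\fm_R$. Otherwise a nonzero tangent vector $\zeta:R\to\F_p[\varepsilon]$ kills every $x_i$. Then $H^3(C\otimes\F_p[\varepsilon])$ has length $2$, and so does its dual $H^0(\Q,\fg_\zeta(1))$. Hence $f$ lifts to an invariant vector, which means that $[\zeta,f]=0$ in $H^1(\Q,\fg(1))$. As $\fg$ is a semisimple module, $\zeta\in H^1(\Q,\fc)$. The local conditions then put $\zeta$ in $\Sh(\omega^{-1})\oplus\Sh(\chi\omega^{-2})$, contradicting \eqref{eq:Sh}.

Write $R=\tilde R/I$, with $\tilde R$ a power series ring in $g$ variables and $I\subset(p,\fm^2)$. The obstruction to lifting the universal representation to $\tilde R/I^2$, with its local conditions, is a class in $H^2(C\otimes I/I^2)$. Represent it by $(\beta_1,\dots,\beta_g)$ with $\beta_i\in I$.

The obstruction vanishes modulo $I'=(\beta_i)+I^2$, so the map $\tilde R/I'\to R$ has a section. The section is surjective, because it is surjective on cotangent spaces mod $p$. Thus $I'=I$, and the $\beta_i$ generate $I$.

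Lift the $x_i$ to $\tilde R$. The cocycle condition says that $\sum x_i\beta_i\in I^2=\sum I\beta_i$. Changing the $x_i$ by elements of $I$, we get $\sum x_i\beta_i=0$. By the claim, $\tilde R=\Z_p[[x_1,\dots,x_g]]$. Exactness of the Koszul complex now gives $\beta=Bx$ with $B$ alternating. No entry of $B$ is a unit, since $I\subset(p,\fm^2)$.
\end{proof}

\subsection{An irreducible point}

\begin{prop}\label{prop:point}
There is a complete discrete valuation ring $A$ with finite residue field $k$, and an admissible $r:\Gamma\to\cG(A)$, with the following properties. Over the fraction field, $r$ is $T$-conjugate to a point of $R$, and $\rho$ is absolutely irreducible. The reduction $\bar r$ is lower triangular, with subdiagonal part $yf'$ for some nonzero $y\in\Sh(\chi\omega^{-1})\otimes k$.
\end{prop}

\begin{proof}
Let $I_+$ and $I_-$ be the ideals of $R$ generated by the entries above and below the diagonal. We first show that $\Spec R\ne V(I_+)\cup V(I_-)$.

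At a point of $V(I_+)$, the diagonal characters are $\epsilon^i\eta_i$, where the $\eta_i$ are everywhere unramified of $p$-power order. In characteristic $p$ they are trivial, so
\begin{equation}\label{eq:meet}
V(I_+,p)\cap V(I_-)=\{\fm_R\}.
\end{equation}
A $\overline\Q_p$-point of $V(I_+)$ outside $V(I_-)$ is diagonal on each $\Gamma_w$, by (a). So it gives a nonzero class in $H^1(E^h,\overline\Q_p(-j))$, unramified everywhere and trivial above $p$, where $j\in\{1,2\}$ and $E^h$ is the Hilbert class field. By duality, this contradicts Soul\'e's theorem \cite{Sou} that $H^2(\fo_{E^h}[1/p],\Q_p(j+1))=0$. Hence $V(I_+)\subset V(I_+,p)\cup V(I_-)$.

Consider the affine space over $\Z_p$ of pairs $(x,B')$, where $B'$ is an alternating matrix. The locus where $x\ne0$ and $B'x=0$ is a vector bundle over the locus $x\neq0$. Its closure is therefore an integral cone of dimension $\binom g2+2$. The completion of this cone at the origin of the special fiber is a domain, being the completion of a graded domain.

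Imposing the $\binom g2$ equations $B'=B(x)$ on this completion gives a closed subset $W\subset\Spec R$, which contains the complement of $V(x)$. By Lemma \ref{lem:conn}, $W\smallsetminus\{\fm_R\}$ is connected.

Let $0\ne y_0\in\Sh(\chi\omega^{-1})$, and let $u$ be the Kummer class of a prime dividing $N$. Represent them by cocycles vanishing on $\Delta$. Then $\exp(sy_0f')\bar r_0$ and $\exp(su\,{}^t\!f)\bar r_0$ are nonconstant $\F_p[[s]]$-points of $R$. They lie in $W$, since $V(x,p)=\{\fm_R\}$. The first lies in $V(I_+,p)$ and the second in $V(I_-)$. By \eqref{eq:meet} and connectedness, these two closed sets cannot cover $W$.

So some prime $\fq$ with $\dim R/\fq=1$ contains neither $I_+$ nor $I_-$. Normalize $R/\fq$. After a finite extension, we may conjugate by $T$ so that the entries below the diagonal have minimal valuation $0$. This increases the valuations above the diagonal. The resulting $r$ has reduction $\bar r$ which is lower triangular and not diagonal.

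By (a), $\bar r$ is diagonal on each $\Gamma_w$. If its subdiagonal vanished, its corner would give a nonzero class in $\Sh(\chi\omega^{-2})\otimes k$. So the subdiagonal is nonzero, and it has the stated form by \eqref{eq:Sh}. Irreducibility follows from \eqref{eq:irr}.
\end{proof}

\section{Automorphy}\label{sec:aut}

Fix $r$ as in Proposition \ref{prop:point}. We show that $A$ has characteristic zero and that $\rho$ is automorphic.

\subsection{An auxiliary field}\label{sec:field}
Through $\bar r$, the space $\fc\otimes k$ is a Galois module, an extension of $\omega^{-1}$ by $\chi\omega^{-2}$. Let $Q_0$ be a finite set of primes outside $S_0$ which split completely in the field cut out by $\bar r$. They are congruent to $1$ mod $p$.

By the Greenberg--Wiles formula, the classes in $H^1(\Q,\fc\otimes k)$ which are unramified outside $Q_0$ and trivial at $S_0$ form a space of dimension at least $2|Q_0|-O(1)$. Those coming from $\chi\omega^{-2}$ span a space of dimension at most $|Q_0|+O(1)$. So, for large $Q_0$, there is such a class $\xi$ with nonzero image $b_0\in H^1(\Q,k(\omega^{-1}))$.

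Let $E_0$ be an imaginary quadratic field in which the primes of $S_0$ split. Let $F_1$ be the compositum of the real quadratic subfield of $EE_0$ and the degree $p$ subfields of the $\Q(\mu_q)$, $q\in Q_0$. Fix a prime $l\nmid pN(p-1)$. Let $F'$ be a layer of the cyclotomic $\Z_l$-extension of $F_1$, and put $E'=EF'$ and $L'=E'(\mu_p)$. From now on $d=[F':\Q]$, and $S$ is the set of places of $F'$ above $pN$. By construction:
\begin{itemize}
\item $p$ is unramified in $E'$, and $\Gal(L'/F')=\Delta$;
\item $E'/F'$ is unramified at all finite places and split at $S$;
\item $d$ and the number of places above $N$ are even, and $q_v$ has order at least $3$ mod $p$ at those places;
\item $\xi$ becomes unramified over $F'$, by Abhyankar's lemma;
\item $y$ and $b_0$ remain nonzero, as $F'/\Q$ is abelian and their characters remain nontrivial.
\end{itemize}
Let $h$ be the $p$-rank of the class group of $L'$. As the layer grows, $|S|$ stays bounded, and so does $h$ by Washington's theorem \cite{Was}. We choose the layer so that
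\begin{equation}\label{eq:big}
2d-12|S|-1>\max(d+1,\;2d-d/|S|)+3h .
\end{equation}

We now use the definitions of \S\ref{sec:adapted} over $F'$, without condition (c). For a finite set $Q$ of places outside $S$ which split completely in $L'$, define $\Gamma_Q$ like $\Gamma$, but allowing ramification at $Q$. We choose the subgroups $\Delta$ compatibly, conjugating $r$ by an element of its image if necessary. We omit the subscript $Q$ when $Q$ is empty.

\subsection{The space of representations}
The following construction is a case of those in \cite{BC09,WE}. Choose topological generators $\gamma_1,\dots,\gamma_e$ of $\Gamma^1_Q$. Let $\hat P$ be the completion of $\Z_p[\SL_3^e]^T$ at the image of the identity mod $p$, and base change $\SL_3^e$ to $\hat P$.

A point above the closed point of $\hat P$ is a tuple of upper unipotent matrices or of lower unipotent matrices. So, modulo any power of the maximal ideal of $\hat P$, the tautological matrices and their conjugates under $r_0(\Delta)$ generate a finite $p$-group. They therefore define a representation of a free pro-$p$ group with $\Delta$-action. Each of its entries lies in a weight space for $T$, which is a finite $\hat P$-module.

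The relations of $\Gamma_Q$ and the conditions (a), (b) are homogeneous equations. Let $\cR_Q$ be the quotient by them, and $P_Q$ its weight zero part. Then $P_Q$ is a complete Noetherian local ring, and $\cR_Q$ is of finite type over it. The completed local ring at a closed point above the closed point of $P_Q$ classifies admissible lifts of the corresponding representation. We record two properties.

First, $P_Q$ is topologically generated by traces of $\rho$. Indeed, by \eqref{eq:dual}, every monomial of weight zero is a product of cyclic products $a_{i_1i_2}(g_1)\cdots a_{i_ji_1}(g_j)$. Such a product is the trace of $\rho(e_{i_1}g_1\cdots e_{i_j}g_j)$, where the $e_i\in\Z_p[\Delta_E]$ are the coordinate idempotents.

Second, at an irreducible point some $u=a_{01}(g_1)a_{10}(g_2)$ is nonzero, and
\begin{equation}\label{eq:torsor}
\cR_Q[1/u]=P_Q[1/u][t^{\pm1}],\qquad t=a_{10}(g_2).
\end{equation}

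Put $\cX=\Spec\cR$. Let $\cZ$ be the open subset of the closed fiber of $\cX\to\Spec P$ on which the function $a_{01}$ is not identically zero. Its points are lower triangular, hence diagonal on each $\Gamma_w$. So they factor through the unramified quotient of $\Gamma^1$, which has $h$ generators. Therefore
\begin{equation}\label{eq:Z}
\dim\cZ\le3h .
\end{equation}

\subsection{Ordinary forms}
Let $G$ be the group of Section \ref{sec:mass} for $E'/F'$, with $\Sigma$ the set of places above $N$. Consider $\Z_p$-valued algebraic modular forms with trivial central character and the following level:
\begin{itemize}
\item all of $G_v$ for $v\mid N\infty$, and hyperspecial outside $S\cup Q$;
\item for $v\in Q$, the elements of the Iwahori subgroup whose diagonal entries are $p$-th powers mod $v$;
\item for $v\mid p$, the matrices which mod $p^j$ are upper triangular with diagonal entries of order prime to $p$.
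\end{itemize}
Take the ordinary part, localize at the Hecke eigenvalues of $\one$ mod $p$, dualize, and pass to the limit over $j$. Call the result $M_Q$.

The diamond operators at $p$ give an action of a power series ring $\Lambda$ over $\Z_p$ in $2d$ variables. Those at $Q$ give an action of $H_Q\simeq(\Z/p)^{2|Q|}$. The group $G(F')/Z(F')$ has no element of order $p$, since $p$ is unramified in $E'$ and $p-1>3$. So Hida theory (\cite[\S2]{Ger}, \cite[\S4]{Tho15}) shows that $M_Q$ is finite free over $\Lambda[H_Q]$, and that its coinvariants under diamond operators are the corresponding modules of lower level.

Characters are not ordinary. So by Proposition \ref{prop:bc}, each eigenform contributing to $M_Q$ has a Galois representation, which we twist by $\epsilon^{-1}$. The twist has determinant $1$. By \eqref{eq:pair}, in a suitable eigenbasis for $\Delta_E$ it extends to an adapted representation.

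This representation satisfies (a) and (b) above $N$, because the base change is Steinberg there. It satisfies (a) above $p$, and the characters $a_{ii}\epsilon^{-i}$ on inertia are given by the diamond operators \cite[Theorem 2.4]{Tho15}. These characters make $P_Q$ a $\Lambda$-algebra. Since traces are limits of Hecke operators, $P_Q$ acts $\Lambda$-linearly on $M_Q$.

Let $\TT$ be the image of $P$ in $\mathrm{End}_\Lambda(M)$. It is finite and torsion-free over $\Lambda$.

Call a prime $\fp$ of $P$ \emph{good} if $p\in\fp$, $\dim P/\fp=1$, the representation at $\fp$ is absolutely irreducible, and each ratio $a_{ii}/a_{jj}$ with $i\ne j$ has infinite order on each inertia group above $p$.

\begin{prop}\label{prop:RT}
If a good prime $\fp$ lies in $\Spec\TT$, then so does every prime $\fq\subset\fp$ of $P$.
\end{prop}

\begin{proof}
The residue field $\kappa$ at $\fp$ is a local field of characteristic $p$. By \eqref{eq:torsor} we have an admissible representation over $\kappa$. In this proof $\rho$ and $\fg$ refer to it.

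\emph{Step 1: the image.} An absolutely irreducible representation of dimension $3$ stays so on a normal subgroup with cyclic quotient, unless it is isomorphic to its twist by a cubic character of that quotient. The set $\{\omega,1,\omega^{-1}\}$ is not stable under a cubic character. So $\rho$ is absolutely irreducible on $\Gamma^1$, and then on every open subgroup, as $p>3$. Thus $\fg$ has no invariants under any open subgroup. By the condition on inertia, every open subgroup also contains elements with three distinct eigenvalues.

\emph{Step 2: the choice of $Q$.} Define local conditions for $\fg$ as follows. At $v\mid p$, take the image of the cohomology of the upper triangular subalgebra $\mathfrak b$. Since $\fp$ is good, $H^2(F'_v,\mathfrak b)=0$. So this image has dimension at most $h^0(F'_v,\fg)+5[F'_v:\Q_p]$. At $v\mid N$, take the classes obtained by varying the superdiagonal matrix $X$. Modulo conjugation by the diagonal torus, they span a space of dimension at most $h^0(F'_v,\fg)$. At $v\in Q$, impose no condition.

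Let $\phi$ be a nonzero class in the dual Selmer group, a subspace of $H^1(F',\fg(1))$. We claim that some $g\in\Gal_{L'}$ has $\rho(g)$ with distinct eigenvalues and $\tr(\phi(g)\rho(g))\ne0$. The argument follows \cite{Tho22}.

Choose an open subgroup $U\subset\Gal_{L'}$, normal in $\Gal_{F'}$, whose image under $(1+\varepsilon\phi)\rho$ has connected Zariski closure. If the claim fails, the product of $\tr(\phi\rho)$ and the discriminant of $\rho$ vanishes on this irreducible variety. The discriminant does not vanish identically, so $\tr(\phi\rho)=0$ on $U$. Then $(1+\varepsilon\phi)\rho$ and $\rho$ have the same trace on $U$. They are conjugate by absolute irreducibility, so $\phi|_U$ is a coboundary. Since $\fg^U=0$, inflation--restriction gives $\phi=0$, a contradiction.

The conditions on $g$ are open. By Chebotarev's theorem, they hold for a Frobenius element at some place $v$ split in $L'$, and then $\phi$ is nonzero at $v$. Repeating this, we find $Q$ such that the dual Selmer group vanishes and $\rho(\mathrm{Frob}_v)$ has distinct eigenvalues for all $v\in Q$.

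Each $v\in Q$ has $h^1-h^0=2$, and each real place has $h^0=3$. The Greenberg--Wiles formula holds over $\kappa$, by passing to the limit from a lattice. It bounds the dimension of the Selmer group by
\begin{equation}\label{eq:sel}
5d-3d+2|Q|=2d+2|Q|.
\end{equation}

\emph{Step 3: freeness.} For $v\in Q$, adjoin to $P_Q$ the values of three universal characters $\psi_{v,i}$ of $F_v'^\times/(\fo_v^\times)^p$ with product $1$. View them as characters of the Weil group, and impose that the characteristic polynomial of each element $g$ in the universal representation be $\prod_i(Y-\psi_{v,i}(g))$. This gives a finite $P_Q$-algebra $P'_Q$, which is also a $\Lambda[H_Q]$-algebra. It acts on $M_Q$ through the Hecke operators of the diagonal torus at $Q$, by local-global compatibility and \cite[\S2.2]{ACC}.

Every eigenform of $M$ occurs in $M_Q$. So some prime $\fp'$ of $P'_Q$ above $\fp$ lies in the support of $M_Q$. Let $\kappa'$ be its residue field, let $B_1=(P'_Q)_{\fp'}$, and let $B_0$ be the localization of $\Lambda[H_Q]$ at the prime below $\fp'$.

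A derivation $P'_Q\to\kappa'$ is determined by its restriction to $P_Q$, because the $\psi_{v,i}$ take distinct values mod $\fp'$ on each Frobenius lift. The restriction is continuous, as it kills $p$ and all $p$-th powers. By \eqref{eq:torsor}, it gives an admissible first order deformation, and so a Selmer class. This class determines it, since $P_Q$ is generated by traces.

Now $\Omega_{\kappa'}$ has dimension $1$, and $\kappa'$ is separable over $\F_p$. So the conormal sequence and \eqref{eq:sel} bound the embedding dimension: $\edim(B_1/p)\le2d+2|Q|-1$. Hence $\edim B_1\le2d+2|Q|$.

On the other hand, $B_0$ is obtained from a regular local ring of dimension $2d$ and residue characteristic $p$ by adjoining $2|Q|$ variables $s$ with relations $(1+s)^p=1$. These relations lie in the square of the maximal ideal. So $\edim B_0=2d+2|Q|$.

Brochard's theorem (\cite[Theorem 1.1]{Bro}, \cite[Theorem 3.1]{BIK}) states the following. If $B_0\to B_1$ is a local map of Noetherian local rings with $\edim B_1\le\edim B_0$, then every finitely generated $B_1$-module which is flat over $B_0$ is free over $B_1$. Thus $(M_Q)_{\fp'}$ is nonzero and free over $B_1$.

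\emph{Step 4: removing $Q$.} Let $\mathfrak a$ be the augmentation ideal of $H_Q$. The ring $(P'_Q/\mathfrak a)\otimes_{P_Q}P$ is the splitting algebra of the Frobenius polynomials at $Q$, so it is finite free over $P$. By going down, it has a prime $\fq'\subset\fp'$ above $\fq$. By Step 3, $\fq'$ lies in the support of $M_Q$, and hence in that of $M_Q/\mathfrak aM_Q$. The latter is the module of Iwahori level at $Q$.

Let $\delta=\prod_{v\in Q}\prod_{i\ne j}(\alpha_{v,i}-q_v\alpha_{v,j})\in P_Q$, where the $\alpha_{v,i}$ are the eigenvalues of a fixed Frobenius lift. Then $\delta\notin\fp$. An eigenform of Iwahori level at $Q$ is either unramified at $Q$, and so occurs in $M$, or is killed by $\delta$. Hence $\delta\cdot\ker(P_Q\to\TT)$ annihilates $M_Q/\mathfrak aM_Q$. It follows that $\fq$ contains $\ker(P\to\TT)$.
\end{proof}

\subsection{Propagation}
Call an irreducible component of $\cX$ \emph{automorphic} if it lies over $\Spec\TT$.

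\begin{lem}\label{lem:good}
Let $z$ be a closed point of $\cZ$. Let $Y\subset\cX$ be a closed subset lying over $\Spec\TT$, with $\dim\cO_{Y,z}\ge2d-12|S|$. Then $Y$ has a point specializing to $z$ which lies only on automorphic components.
\end{lem}

\begin{proof}
The ring $B=\hat\cO_{Y,z}/p$ has dimension at least $2d-12|S|-1$. We bound two closed subsets of $\Spec B$.

By \eqref{eq:irr}, the reducible points are lower triangular. On this locus $a_{11}\omega^{-1}$ is a pro-$p$ character of $\Gal_{E'}$, unramified outside $S$. Leopoldt's conjecture holds for the abelian field $E'$ \cite{Bru}, so such characters form a space of dimension $d+1$. The fiber over the trivial character lies in $\cZ$. By \eqref{eq:Z}, the reducible locus has dimension at most $d+1+3h$.

The locus where some ratio has finite order on an inertia group above $p$ lies over a closed subset of $\Spec\Lambda/p$ of dimension at most $2d-d/|S|$. As $\TT$ is finite over $\Lambda$, its closed fiber again lies in $\cZ$. So it has dimension at most $2d-d/|S|+3h$.

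By \eqref{eq:big}, some prime of $B$ with one-dimensional quotient avoids both loci. It lies over a good prime in $\Spec\TT$, and Proposition \ref{prop:RT} applies.
\end{proof}

\begin{lem}\label{lem:prop}
If a connected component of $\cZ$ meets an automorphic component of $\cX$, then it meets only automorphic components.
\end{lem}

\begin{proof}
Let $z$ be a closed point of $\cZ$. By obstruction theory and the global Euler characteristic formula, the ring of adapted lifts of $z$ has a presentation in which the number of variables exceeds the number of relations by at least $h^1(\fg)-h^2(\fg)\ge5d$.

For $v\mid p$, the group $\Gal_{F'_v}$ is topologically generated by $[F'_v:\Q_p]+2$ elements \cite[Theorem 7.4.1]{NSW}, and (a) imposes three equations on each. For $v\mid N$, the group $\Gamma_w$ has two generators, giving at most $12$ equations. So $\hat\cO_{\cX,z}$ is a quotient of a power series ring in $a$ variables over the Witt vectors by $b$ elements, where $a-b\ge2d-12|S|$.

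Let $X_1$ be the union of the automorphic components, and $X_2$ the union of the others. If both contained $z$, then Lemma \ref{lem:conn} would show that $X_1\cap X_2$ has dimension at least $2d-12|S|$ at $z$. This contradicts Lemma \ref{lem:good}. So $X_1\cap\cZ$ and $X_2\cap\cZ$ are disjoint closed sets covering $\cZ$.
\end{proof}

\begin{lem}\label{lem:start}
The point $\bar r|_{\Gal_{F'}}$ of $\cZ$ lies only on automorphic components.
\end{lem}

\begin{proof}
Let $\Sh'$ denote the group $\Sh(\omega^{-1})$ over $F'$. We have $0\ne b_0\in\Sh'\otimes k$, so $p\mid\zeta_{F'}(-1)$ by Lemma \ref{lem:Sh}. Apply the mass formula congruence \cite[Theorem 8.1]{MW} to a maximal order in the definite quaternion algebra over $F'$ ramified at the places above $N$. It gives a cuspidal Hilbert eigenform of parallel weight $2$ and trivial character. This form is an unramified twist of Steinberg above $N$ and is unramified elsewhere, with eigenvalues congruent to $1+q_v$. In particular, it is ordinary above $p$.

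The base change to $E'$ of its adjoint lift \cite{GJ} is $\Sigma$-special and is Steinberg above $N$. By Proposition \ref{prop:bc}, it contributes to $M$.

By Ribet's lemma \cite{Rib}, the two-dimensional Galois representation of the Hilbert form has a lattice whose reduction is a nonsplit extension of $\omega$ by $1$. Passing to the adjoint, we obtain an irreducible point of $\cX$ over $\Spec\TT$ which specializes to
\[ z_0=\exp(b_1f)\bar r_0\in\cZ,\qquad 0\ne b_1\in\Sh'\otimes\overline\F_p. \]
Choose a component of $\Spec\TT$ through the image of this point. Let $Y$ be the closure of its preimage in the open set \eqref{eq:torsor}. By the dimension formula, $\dim\cO_{Y,z_0}=2d+2$. Lemma \ref{lem:good} now shows that $z_0$ lies on an automorphic component.

By Lemma \ref{lem:prop}, it remains to connect $z_0$ to $\bar r$ in $\cZ$. The points $\exp(bf)\bar r_0$, for nonzero $b\in\Sh'\otimes\overline\F_p$, form a connected subset of $\cZ$. It contains $z_0$ and $\exp(b_0f)\bar r_0$.

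Represent $\xi$ over $F'$ by a cocycle vanishing on $\Delta$. It then vanishes on each $\Gamma_w$. Since $\fc$ is commutative, $\exp(s\xi)\bar r$ is a family of admissible representations. Its subdiagonal part is $sb_0f+yf'$, which is never zero because $b_0$ and $y$ belong to different characters of $\Delta$. So the family lies in $\cZ$, and at $s=0$ it is $\bar r$. For $s\neq0$, conjugate by $T$ to divide the subdiagonal by $s$. As $s\to\infty$, the conjugated family tends to $\exp(b_0f)\bar r_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:K2}]
The restriction of $r$ to $F'$ is an $A$-point of $\cX$. By Lemma \ref{lem:start}, the resulting map $P\to A$ factors through $\TT$. By (c), it kills the augmentation ideal $\mathfrak a_\Lambda$ of $\Lambda$. So its kernel lies in the support of $M/\mathfrak a_\Lambda M$, which is a finite free $\Z_p$-module of classical forms.

The restriction $\rho|_{\Gal_{E'}}$ is semisimple by Clifford's theorem, and it has $a_{01}\neq0$. So it is absolutely irreducible by \eqref{eq:irr}, and the kernel is not the maximal ideal of $P$. Hence $A$ has characteristic zero, and $\rho|_{\Gal_{E'}}$ comes from a classical eigenform.

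By solvable descent \cite[Lemma 1.4]{BLGHT}, $\rho\otimes\epsilon$ is attached to a conjugate self-dual cuspidal representation $\Pi$ of $\GL_3(\A_E)$ with the infinitesimal character of the trivial representation. Its central character is trivial, as $\det\rho=1$.

By local-global compatibility and (c), $\Pi$ is unramified away from $N$. By (b), its components above $N$ have the cuspidal support of the trivial representation. They are generic, so they are Steinberg.

At a nonsplit prime $v$, the Satake parameter of $\Pi$ is stable under inversion and has determinant $1$. So it is $(\alpha,1,\alpha^{-1})$, with $|\alpha|=1$ by temperedness. The local packet consists of the constituents of the corresponding unitary unramified principal series, and one of these is $K_v$-spherical.

Proposition \ref{prop:bc} now gives a cuspidal $\pi$ of level $\Sigma$ with trivial central character, which is Steinberg at $\Sigma$. The semisimplified reduction of $\rho$ is $\omega\oplus1\oplus\omega^{-1}$, so $\pi$ is Hecke congruent to $\one$ mod $p$. This proves Theorem \ref{thm:K2}, and with it Theorem C.
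\end{proof}

\end{document}
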